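\documentclass[11pt,oneside]{article}
\usepackage{geometry,amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbX}{\mathbb{X}}
\newcommand{\mcH}{\mathcal{H}}
\newcommand{\mcX}{\mathcal{X}}
\newcommand{\bfu}{\mathbf{u}}
\newcommand{\bfv}{\mathbf{v}}
\newcommand{\bfr}{\mathbf{r}}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks

\title{A semigroup approach to the two dimensional hyperbolic Anderson model
with a nonlinear noise coefficient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
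We prove a product estimate for the wave operator that resembles the semigroup
form of the reconstruction theorem \cite{OW19,Ho23,HT24}. With it we construct the
global-in-time solution of the renormalized two dimensional wave equation
$(\partial_t^2-\Delta)u=g(u)\xi$, where $\xi$ is a spatial white noise and
$g$ is an arbitrary $C_b^3$ function, for all initial values of finite energy.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The generalized parabolic Anderson model $(\partial_t-\Delta)u=g(u)\xi$, with a
two dimensional spatial white noise $\xi$, was one of the first equations solved
by regularity structures \cite{Hai14} and by paracontrolled calculus
\cite{GIP15}. It is now known to have global solutions on the torus \cite{CFW24}
and on the plane \cite{SZZ26}. In regularity structures, the ill-defined product
$g(u)\xi$ is supplied by the \emph{reconstruction theorem}. Otto and Weber
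\cite{OW19} and Hoshino \cite{Ho23} proved theorems of this kind with a semigroup
$\{Q_s\}_{s>0}$ that smooths in both time and space. Hoshino and Takano
\cite{HT24} extended the method to allow a singularity at the initial time, and
applied it to the above equation with a variable coefficient. The principle is to
split a distribution as $Q_sF+(1-Q_s)F$. The first part is computed from a local
description of $F$, and the second is small in a weaker norm. The singular object
is then obtained from a Cauchy estimate between neighbouring scales.

Much less is known about the hyperbolic counterpart
\begin{equation}\label{eq:HAM}
(\partial_t^2-\Delta)u(t,x)=g\big(u(t,x)\big)\xi(x)
\qquad((t,x)\in\bbR\times\bbT^2).
\end{equation}
The noise has regularity below $-1$, so the product requires more than one
derivative of $u$. Duhamel's formula gains a single derivative and does not even
place $u$ in $L^2$. For $g(u)=u$ one can avoid this difficulty by the spectral
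theory of the Anderson Hamiltonian, as in \cite{GUZ20,MZ24}. That route is closed
for nonlinear $g$. The linear equation has also been studied in the Skorokhod
sense \cite{BCC22}, and for noises regular enough to need no renormalization
\cite{CDST23}. Nonlinear coefficients were treated in one space dimension by
Young integration \cite{QT07}, and Chouk and Gubinelli \cite{CG14} raised the
problem of a theory of hyperbolic equations beyond the Young regime. In two
dimensions, a product of a nonlinear function with a distribution appears in the
hyperbolic sine-Gordon model, which is solved in \cite{ORSW21} when that
distribution has regularity above $-1/2$. See also \cite{CLO26} for a recent
pathwise theory with power nonlinearities and multiplicative noises that are
white or fractional in time. To our knowledge, no solution theory for
\eqref{eq:HAM} with nonlinear $g$ was available, even locally in time.

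In this paper we solve \eqref{eq:HAM} globally in time. We allow independent
white noises $\xi_1,\dots,\xi_n$ and coefficients $g_1,\dots,g_n\in C_b^3(\bbR)$,
and consider
\begin{equation}\label{eq:ren}
(\partial_t^2-\Delta)u_\eps
=\sum_{i=1}^n\big\{g_i(u_\eps)\xi_{i,\eps}-C_\eps\,(g_ig_i')(u_\eps)\big\},
\qquad C_\eps=\frac1{2\pi}\log\frac1\eps+c_\rho,
\end{equation}
where $\xi_{i,\eps}=\rho_\eps*\xi_i$ and $c_\rho$ is an explicit constant. Almost
surely, for every initial value in $H^1\times L^2$, the pair
$(u_\eps,\partial_tu_\eps)$ converges at a polynomial rate in
$C([-T,T];H^\sigma\times H^{\sigma-1})$, for all $T>0$ and $\sigma<1$. The limit
does not depend on $\rho$ and satisfies the equation with a renormalized product.
It extends to a global flow on a space slightly larger than $H^1\times L^2$, with
H\"older dependence on the initial value (see Theorem \ref{thm:main}). The
convergence also holds on the whole plane (see Corollary \ref{cor:plane}).
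Our argument differs from the semigroup approach in three respects.
\begin{itemize}
\item[(i)]
A wave does not have a local Taylor expansion of order greater than one. We
replace modelled distributions by functions $b$ for which
$(\partial_t^2-\Delta)b$ is a multiple of the noise up to an $L^1$ error. Their
products with the noise can still be identified after applying $Q_s$ (see Theorem
\ref{thm:reconst}). The smoothing in time is essential here, because the
resonance between a free wave and a static noise oscillates in time.
\item[(ii)]
There is no Schauder estimate. Instead we prove that, if the noise is cut off at
frequency $K$, the linearized equation amplifies perturbations on bounded time
intervals by less than any power of $K$ (see Theorem \ref{thm:mult} and
Proposition \ref{prop:resolvent}). This uses only the energy bound of order
$\log K$ and the reconstruction theorem.
\item[(iii)]
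We do not solve a fixed point problem. The Cauchy estimate is proved for the
solutions themselves. A change of scale from $K$ to $2K$ produces a forcing of
size $K^{-\delta}$, which is enough in view of (ii).
\end{itemize}

Several ingredients are borrowed. The spacetime smoothing by $Q_s$ is as in
\cite[Proposition 2.8 and Theorem 3.7]{HT24}, although we use no result of that
paper as a black box. Playing a polynomial gain against logarithmic losses is the
strategy of Debussche and Weber \cite{DW18} and of Tzvetkov and Visciglia
\cite{TV23} for the Schr\"odinger equation with a white noise potential. The use
of $|\nabla\Delta^{-1}\xi|^2$ as the renormalized object comes from \cite{HL15}.
The function spaces and the null form identities go back to \cite{Bo93,KM93}.

We also state what is not proved. Uniqueness is meant in the sense of Theorem
\ref{thm:main}, that is, as uniqueness of the limit of approximations. We do not
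prove it among all distributional solutions. The method does not cover noises that
are rougher than the two dimensional white noise by a positive power, and the
rates are not optimized.

Section \ref{sec:pre} introduces the function spaces and the models. The
reconstruction theorem is proved in Section \ref{sec:rec}, and the linearized
equation is estimated in Section \ref{sec:lin}. These sections are deterministic.
Section \ref{sec:app} applies them to the white noise.

\bigskip
\noindent{\bf Notations}
\medskip

We write $\bbT^2=(\bbR/\Lambda\mathbb Z)^2$ for a fixed $\Lambda>0$,
$\Box=\partial_t^2-\Delta$, and $\partial=(\partial_t,\nabla)$. Repeated indices
$i,j$ are summed over $\{1,\dots,n\}$. We set
$L^qL^p=L^q(\bbR;L^p(\bbT^2))$ and $\mcH^\sigma=H^\sigma\times H^{\sigma-1}$, and
write $\bfu(t)=(u(t),\partial_tu(t))$. The Fourier variables of $(t,x)$ are
$(\omega,k)$. For $N\in\{1,2,4,\dots\}$, $P_N$ is the smooth Littlewood--Paley
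projection in $x$, supported in $N/2\le|k|\le2N$ if $N\ge2$.

We fix $T,R\ge1$, the interval $I=[-T-1,T+1]$, and a function
$\theta\in C_c^\infty(\bbR)$ supported in $I$ and equal to $1$ near $[-T,T]$.
The parameter $K\ge4$ is a frequency cutoff, and
$$\ell:=\log K.$$
The constant in $A\lesssim B$ may depend on $\Lambda,n,g,T,R$, on the mollifiers,
and on fixed exponents. It never depends on $K$, $N$, or the parameters $L$ and
$s$ below.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}\label{sec:pre}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Throughout the paper we use the spacetime heat semigroup
$Q_s=e^{s(\partial_t^2+\Delta)}$. It is a contraction on every $L^qL^p$. For
$s\in(0,1]$, $q\in[1,\infty]$, and $m\in\{0,1,2\}$, it satisfies
\begin{equation}\label{eq:Q}
\|Q_s\partial^mF\|_{L^qL^2}\lesssim s^{-m/2}\|F\|_{L^qL^2},\qquad
\|Q_sF\|_{L^qL^2}\lesssim s^{-1/2}\|F\|_{L^qL^1}.
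\end{equation}

\subsection{Weighted Fourier restriction spaces}

\begin{defi}
For $L\ge1$, set $m_L(\omega,k)=(L+|k|)\big(L+\big||\omega|-|k|\big|\big)$. For
$\beta\in\bbR$, let $\mcX_L^\beta$ be the space with the norm
$\|m_L^\beta\widehat w\|_{L^2}$, and let $\mcX^\beta=\mcX_1^\beta$. For a bounded
function $V$ on $\bbR\times\bbT^2$, we define
$$
|V|_L:=\sup\Big\{\Big|\int Vww'\,dt\,dx\Big|\ ;\
\|w\|_{\mcX_L^{1/2}}\le1,\ \|w'\|_{\mcX_L^{1/2}}\le1\Big\}.
$$
\end{defi}

Thus $|V|_L$ is the norm of the multiplication by $V$ from $\mcX_L^{1/2}$ to
$\mcX_L^{-1/2}$. Directly from the definition,
\begin{equation}\label{eq:m}
m_L\ge\tfrac12L(L+|\omega|+|k|),\qquad m_1\le m_L\le L^2m_1.
\end{equation}
The only dispersive input is the Strichartz estimate
\begin{equation}\label{eq:Str}
\|e^{\pm it|\nabla|}f\|_{L^8([0,1];L^4(\bbT^2))}\lesssim\|f\|_{H^{3/8}},
\end{equation}
which follows from the same estimate on $\bbR^2$ (see e.g.\ \cite{KT98}) and the
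finite speed of propagation.

\begin{lem}\label{lem:emb}
\begin{enumerate}
\item For $p\in[2,4]$, we have
$\|w\|_{L^2L^p}\lesssim L^{-2/p}\|w\|_{\mcX_L^{1/2}}$.
\item We have $\|w\|_{L^2L^4}\lesssim\|w\|_{\mcX^{4/9}}$.
\item For $\beta\in[0,1/2)$ and $\chi\in C_c^\infty(\bbR)$, we have
$\|{\bf1}_{t>0}\chi F\|_{\mcX^{-\beta}}
\lesssim\|\chi\|_{C^1}\|F\|_{\mcX^{-\beta}}$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) follows from $H^{1-2/p}\subset L^p$, since \eqref{eq:m} gives
$(L+|k|)^{1-2/p}\lesssim L^{-2/p}m_L^{1/2}$.

For the other assertions, note that
$\big||\omega|-|k|\big|=\min_\pm\big|\omega\mp|k|\big|$. Hence, for $\beta\ge0$,
$\mcX^\beta$ is the sum of the two spaces $e^{\pm it|\nabla|}H_t^\beta H_x^\beta$,
with equivalent norms.

(ii) The map $v\mapsto e^{\pm it|\nabla|}v$ is bounded from $L^2_tH_x^{1/2}$ to
$L^2L^4$ by the Sobolev embedding. It is also bounded from $H^1_tH_x^{3/8}$ to
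$L^2L^4$. Indeed, writing $v(t)=v(h)+\int_h^t\partial_tv$ for an integer $h$, we
obtain from \eqref{eq:Str} and Minkowski's inequality
$$
\|e^{\pm it|\nabla|}v\|_{L^2([h,h+1];L^4)}\lesssim\|v\|_{H^1([h,h+1];H^{3/8})},
$$
and we sum the squares over $h$. Interpolation with the parameter $4/9$ gives
the claim, because $\frac59\cdot\frac12+\frac49\cdot\frac38=\frac49$.

(iii) The multiplications by ${\bf1}_{t>0}$ and $\chi$ are bounded on
$H^\beta(\bbR)$ and commute with $e^{\pm it|\nabla|}$. So they are bounded on
$\mcX^\beta$, and on $\mcX^{-\beta}$ by duality.
\end{proof}

The next lemma says that the part $(1-Q_s)F$ is small.

\begin{lem}\label{lem:split}
Let $L\ge1$ and $s\in(0,1]$.
\begin{enumerate}
\item For $p\in[2,\infty]$, we have $|V|_L\lesssim L^{2/p-2}\|V\|_{L^\infty L^p}$.
\item We have $|(1-Q_s)V|_L\lesssim s^{1/36}\|V\|_{L^\infty L^2}$.
\item We have
$\|F\|_{\mcX^{-17/36}}\lesssim s^{1/72}\|F\|_{L^2L^{4/3}}+\|Q_sF\|_{L^2L^2}$.
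\end{enumerate}
\end{lem}

\begin{proof}
(i) follows from H\"older's inequality and Lemma \ref{lem:emb}-(i).

(ii) Let $\tau_h$ be the translation by $h\in\bbR^3$. By \eqref{eq:m}, the symbol
of $\tau_h-1$ is $O(|h|^{1/18}m_1^{1/18})$. Lemma \ref{lem:emb}-(ii) then gives
$\|\tau_hw-w\|_{L^2L^4}\lesssim|h|^{1/18}\|w\|_{\mcX^{1/2}}$, and therefore
$$
\|\tau_h(ww')-ww'\|_{L^1L^2}
\lesssim|h|^{1/18}\|w\|_{\mcX_L^{1/2}}\|w'\|_{\mcX_L^{1/2}}.
$$
Averaging over $h$ with the heat kernel bounds $\|(1-Q_s)(ww')\|_{L^1L^2}$. We
conclude by the symmetry of $Q_s$.

(iii) The symbol of $1-Q_s$ is $O(s^{1/72}m_1^{1/36})$, and
$L^2L^{4/3}\subset\mcX^{-4/9}$ by the dual of Lemma \ref{lem:emb}-(ii).
\end{proof}

\subsection{Models}

\begin{defi}\label{def:model}
A \emph{model at scale $K$} is a triple
$(Y,\mu,C)\in C^\infty(\bbT^2;\bbR^n)\times\bbR^n\times\bbR$ such that
$|\mu|\le R$, $|C|\le R\ell$, and
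\begin{equation}\label{eq:model}
N\|P_NY\|_{L^{16}}+N(\log2N)^{-1/2}\|P_NY\|_{L^\infty}\le R\,(1\wedge K/N)^3
\end{equation}
for every $N$. We write $\zeta=-\Delta Y$.
\end{defi}

The models at scale $K$ form a convex set. By \eqref{eq:model} and the
Littlewood--Paley inequality
$\|f\|_{L^{16}}^2\lesssim\sum_N\|P_Nf\|_{L^{16}}^2$, we have
\begin{equation}\label{eq:Y}
\|\nabla Y\|_{L^{16}}\lesssim\ell^{1/2},\qquad
\|\zeta\|_{L^\infty}\lesssim K\ell^{1/2},\qquad
\|\nabla\zeta\|_{L^2}\lesssim K^2.
\end{equation}
The equation associated with a model is
\begin{equation}\label{eq:E}
\Box u=g_i(u)(\zeta_i+\mu_i)-C\,(g_ig_i')(u).
\end{equation}
Its right-hand side is bounded and globally Lipschitz in $u$. Hence it has a
unique solution $\bfu\in C(\bbR;\mcH^1)$ for each initial value in $\mcH^1$. This
solution is continuously differentiable along any smooth curve of models and
initial values, because $u\mapsto f(u)$ is $C^1$ from $H^1$ to $L^2$ for
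$f\in C_b^2$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Reconstruction of modelled waves}\label{sec:rec}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section and the next, $(Y,\mu,C)$ is a model at scale $K$.

\subsection{Modelled waves}

\begin{defi}
A function $c$ supported in $I\times\bbT^2$ is called a \emph{coefficient} if
$$
\|c\|_{L^\infty}\lesssim1,\qquad\|\partial c\|_{L^\infty L^2}\lesssim\ell^{1/2}.
$$
A coefficient $b$ is called a \emph{modelled wave} if there are coefficients
$b^{(1)},\dots,b^{(n)}$, called its \emph{derivatives}, such that
$$
\|\Box b-b^{(i)}\zeta_i\|_{L^\infty L^1}\lesssim\ell.
$$
\end{defi}

Estimates for these objects depend on the constants implicit in the definition,
which will always be independent of $K$.

\begin{lem}\label{lem:energy}
Let $u$ solve \eqref{eq:E} with $\|\bfu(0)\|_{\mcH^1}\le R\ell^{1/2}$.
\begin{enumerate}
\item For $t\in I$, we have $\|\bfu(t)\|_{\mcH^1}\lesssim\ell^{1/2}$ and
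$\|\partial_t^2u(t)\|_{H^{-2}}\lesssim\ell$.
\item If $\|\bfu(0)\|_{\mcH^2}\le RK^2$, then
$\|\bfu(t)\|_{\mcH^2}\lesssim K^2$ for $t\in I$.
\item Let $f\in C_b^2(\bbR)$ and let $\psi$ be a fixed smooth function supported
in $I\times\bbT^2$. Then $\psi f(u)$ is a modelled wave with derivatives
$\psi\,(f'g_i)(u)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Consider the energy
$$
\mathcal E=\int_{\bbT^2}\Big\{\frac12|\partial u|^2
-g_i(u)\nabla u\cdot\nabla Y_i+\frac C2(g_ig_i)(u)\Big\}dx.
$$
If $G_i$ is a primitive of $g_i$, the integral of the second term is
$-\int G_i(u)\zeta_i$. Hence
$\frac{d}{dt}\mathcal E=\int\mu_ig_i(u)\partial_tu$. Since $g$ is bounded and
$\|\nabla Y\|_{L^2}^2+|C|\lesssim\ell$, we have
$$
\tfrac14\|\partial u\|_{L^2}^2-O(\ell)\le\mathcal E
\le\|\partial u\|_{L^2}^2+O(\ell).
$$
Gronwall's inequality gives the bound on $\partial u$, and integration in time
gives the bound on $u$. The bound on $\partial_t^2u$ follows from $L^1\subset H^{-2}$ and
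$$g_i(u)\zeta_i=-\nabla\cdot(g_i(u)\nabla Y_i)+g_i'(u)\nabla u\cdot\nabla Y_i.$$

(ii) By (i) and \eqref{eq:Y}, the $H^1$ norm of the right-hand side of
\eqref{eq:E} is $O(K^2)$. We apply the linear energy estimate.

(iii) This follows from (i) and the chain rule
\begin{equation}\label{eq:chain}
\Box f(u)=f'(u)\Box u+f''(u)\big(|\partial_tu|^2-|\nabla u|^2\big),
\end{equation}
which is justified by mollifying $u$, since $\partial u\in L^2_{\rm loc}$ and
$\Box u\in L^\infty$.
\end{proof}

\subsection{Reconstruction theorem}

Given $Z\in C^\infty(\bbT^2)$, or a finite family of such functions, we write
$F\simeq F'$ if
$$
\|Q_s(F-F')\|_{L^qL^2}\lesssim s^{-1}\ell\,\|Z\|_{L^\infty}
\qquad(s\in(0,1],\ q\in[1,\infty]).
$$
No derivative of $Z$ appears on the right-hand side. In applications, $-\Delta Z$
is the part of the noise at a high frequency $N$, and $\|Z\|_{L^\infty}$ is of
order $N^{-1}$ up to logarithms.

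\begin{thm}\label{thm:reconst}
Let $b$ be a modelled wave, $c$ a coefficient, and $Z,\Omega\in C^\infty(\bbT^2)$.
Then
\begin{gather}
cZ\zeta_i\simeq c\,\nabla Y_i\cdot\nabla Z\quad\text{for each }i,\label{eq:R1}\\
-b\Delta Z\simeq\nabla b\cdot\nabla Z\simeq Z\Box b
\simeq b^{(i)}\nabla Y_i\cdot\nabla Z.\label{eq:R2}
\end{gather}
Moreover, for $s\in(0,1]$ and $q\in[1,\infty]$,
\begin{equation}\label{eq:R3}
\|Q_s(c\,\Omega)\|_{L^qL^2}\lesssim s^{-1/2}\ell^{1/2}\|\Omega\|_{H^{-1}}.
\end{equation}
\end{thm}

\begin{proof}
All functions to which $Q_s$ is applied are supported in $I\times\bbT^2$, so
their $L^q$ norms in time are controlled by their $L^\infty$ norms. Since $Z$ does
not depend on $t$, we have the identities
\begin{align*}
cZ\zeta_i-c\,\nabla Y_i\cdot\nabla Z
&=-\nabla\cdot(cZ\nabla Y_i)+Z\,\nabla c\cdot\nabla Y_i,\\
-b\Delta Z-\nabla b\cdot\nabla Z&=-\Delta(bZ)+\nabla\cdot(Z\nabla b),\\
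\nabla b\cdot\nabla Z-Z\Box b&=\nabla\cdot(Z\nabla b)-\partial_t(Z\partial_tb),\\
Z\Box b-b^{(i)}Z\zeta_i&=Z\big(\Box b-b^{(i)}\zeta_i\big).
\end{align*}
Each term on the right is either a derivative of order at most two of a function
of size $O(\ell^{1/2}\|Z\|_{L^\infty})$ in $L^\infty L^2$, or a function of size
$O(\ell\|Z\|_{L^\infty})$ in $L^\infty L^1$. By \eqref{eq:Q}, all of them are
$\simeq0$. This proves \eqref{eq:R1} and \eqref{eq:R2}.

For \eqref{eq:R3}, write $\Omega=\Omega_0+\nabla\cdot\Omega_1$ with
$\|\Omega_0\|_{L^2}+\|\Omega_1\|_{L^2}\lesssim\|\Omega\|_{H^{-1}}$. Then
$c\,\Omega=c\,\Omega_0+\nabla\cdot(c\,\Omega_1)-\nabla c\cdot\Omega_1$, and we use
\eqref{eq:Q} again.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Estimates for the linearized equation}\label{sec:lin}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We first show that the product of a modelled wave with the noise is a small
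multiplier on $\mcX_L^{1/2}$ for some $L\ll\log K$. We then deduce a bound on the
solutions of the linear wave equation with this potential.

\subsection{Multiplier estimate}

\begin{lem}\label{lem:para}
For $N\ge2$, let $a^N$ be a function whose spacetime Fourier transform is
supported in $\{|(\omega,k)|\le N/16\}$, with $\|a^N\|_{L^\infty}\lesssim1$. Then,
for each $i$,
$$
\Big|\sum_{N\ge2}a^NP_N\zeta_i\Big|_L\lesssim L^{-7/8}\ell^{1/2}.
$$
\end{lem}

\begin{proof}
Set $V_N=a^NP_N\zeta_i$ and take $w,w'$ in the unit ball of $\mcX_L^{1/2}$. Let
$w_N^<$ be the sharp Fourier restriction of $w$ to $\{|(\omega,k)|\le N/16\}$, and
let $w_N^>=w-w_N^<$. We decompose
$$
ww'=w_N^>w_N'^>+w_N^<w'+w_N^>w_N'^<.
$$
By \eqref{eq:model} we have $\|V_N\|_{L^\infty}\lesssim N\ell^{1/2}$, and by
\eqref{eq:m} we have
$$
\sum_NN\|w_N^>\|_{L^2L^2}^2\lesssim\big\||(\omega,k)|^{1/2}\widehat w\big\|_{L^2}^2
\lesssim L^{-1}.
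$$
Hence the first product contributes $O(L^{-1}\ell^{1/2})$ to
$\sum_N\int V_Nww'$.

The Fourier transform of $V_Nw_N^<$ is supported in
$$
D_N=\{|\omega|\le N/8,\ 3N/8\le|k|\le3N\}.
$$
These sets have bounded overlap, and $m_L\gtrsim N^2$ on $D_N$. Therefore
$\sum_NN^2\|{\bf1}_{D_N}\widehat{w'}\|_{L^2}^2\lesssim1$. By the Cauchy--Schwarz
inequality and Lemma \ref{lem:emb}-(i) with $p=16/7$,
\begin{align*}
\sum_N\Big|\int V_Nw_N^<w'\Big|
&\lesssim\Big(\sum_NN^{-2}\|V_Nw_N^<\|_{L^2L^2}^2\Big)^{1/2}\\
&\lesssim L^{-7/8}\Big(\sum_NN^{-2}\|P_N\zeta_i\|_{L^{16}}^2\Big)^{1/2}
\lesssim L^{-7/8}\ell^{1/2}.
\end{align*}
The third product is estimated in the same way, with the roles of $w$ and $w'$
exchanged.
\end{proof}

\begin{thm}\label{thm:mult}
Let $a_1,\dots,a_n$ be modelled waves and let $\|V_0\|_{L^\infty}\lesssim\ell$.
For $L=\ell^{9/10}$, we have
$$
|a_j\zeta_j+V_0|_L\lesssim\ell^{-3/40}.
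$$
\end{thm}

\begin{proof}
By Lemma \ref{lem:split}-(i), both $V_0$ and $a_jP_1\zeta_j$ contribute
$O(L^{-2}\ell)=O(\ell^{-4/5})$. We fix $j$ and write $a=a_j$, $Z_N=P_NY_j$, and
$\zeta^N=-\Delta Z_N$ for $N\ge2$. Let $a^N$ be the convolution of $a$ with
$N^3\phi(N\cdot)$, where $\phi$ is a Schwartz function on $\bbR^3$ of integral one
whose Fourier transform is supported in the ball of radius $1/16$. By Lemma
\ref{lem:para},
$$\Big|\sum_Na^N\zeta^N\Big|_L\lesssim\ell^{-63/80+1/2}\le\ell^{-1/4}.$$
It remains to estimate the sum of $W_N=(a-a^N)\zeta^N$. Since
$\|a-a^N\|_{L^\infty L^2}\lesssim N^{-1}\|\partial a\|_{L^\infty L^2}$, we have
\begin{equation}\label{eq:W}
\|W_N\|_{L^\infty L^2}\lesssim\ell^{1/2}(\log N)^{1/2}.
\end{equation}

\noindent{\bf(1) Low frequencies.} By \eqref{eq:W} and Lemma
\ref{lem:split}-(i),
$$
\sum_{N\le\ell^{100}}|W_N|_L\lesssim L^{-1}\ell^{1/2}(\log2\ell)^{3/2}
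\lesssim\ell^{-1/4}.
$$

\noindent{\bf(2) High frequencies.} For $N>\ell^{100}$, set $s=s_N=N^{-1/2}$ and
decompose
\begin{align*}
W_N&=(1-Q_s)W_N-Q_s(a^N\zeta^N)
+Q_s\big(a\zeta^N-a^{(i)}\nabla Y_i\cdot\nabla Z_N\big)\\
&\quad+Q_s\big(a^{(i)}\nabla Y_i\cdot\nabla Z_N\big).
\end{align*}
By \eqref{eq:W} and Lemma \ref{lem:split}-(ii), the first term has
$|\cdot|_L$ norm $O(N^{-1/80}\ell^{1/2})$. The spatial frequencies of
$a^N\zeta^N$ are at least $N/4$, so the second term is $O(Ne^{-N^{3/2}/16})$ in
$L^\infty L^2$. By \eqref{eq:R2}, the third term is
$$
O\big(N^{1/2}\ell\,\|Z_N\|_{L^\infty}\big)=O(N^{-1/3}\ell)
$$
in $L^\infty L^2$. Using Lemma \ref{lem:split}-(i) for the last two, we see that
these three terms contribute $O(\ell^{-3/4})$ after summation over $N>\ell^{100}$.

For the fourth term, \eqref{eq:model} and \eqref{eq:Y} give
$$
\sum_N\big\|Q_{s_N}\big(a^{(i)}\nabla Y_i\cdot\nabla Z_N\big)\big\|_{L^\infty L^8}
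\lesssim\|\nabla Y\|_{L^{16}}\sum_N\|\nabla Z_N\|_{L^{16}}\lesssim\ell^{3/2}.
$$
By Lemma \ref{lem:split}-(i) with $p=8$, its contribution is
$O(L^{-7/4}\ell^{3/2})=O(\ell^{-3/40})$.
\end{proof}

\subsection{Growth of solutions}

\begin{prop}\label{prop:resolvent}
There is a universal constant $c_0>0$ with the following property. Let $L\ge1$
and $\beta\in[0,1/2)$. Let $V$ be a bounded function with $|V|_L\le c_0$, and let
$F\in L^2L^2$ be supported in $I\times\bbT^2$. If
$\bfr=(r,\partial_tr)\in C([0,T];\mcH^{1/2})$ solves $\Box r=Vr+F$, then
$$
\|r\|_{L^2([0,T]\times\bbT^2)}\lesssim e^{(T+2)L}
\Big\{\|F\|_{\mcX^{-\beta}}
+(1+\|V\|_{L^\infty})^{1-2\beta}\|\bfr(0)\|_{\mcH^{1/2}}\Big\}.
$$
\end{prop}

\begin{proof}
Let $r_0$ be the free wave with the same initial value as $r$. Then
$\|\theta r_0\|_{\mcX^{1/2}}\lesssim\|\bfr(0)\|_{\mcH^{1/2}}$. Since
$|V|_1\le L^2|V|_L$ by \eqref{eq:m}, interpolation gives
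$$
\|V\theta r_0\|_{\mcX^{-\beta}}
\le\|V\theta r_0\|_{\mcX^{-1/2}}^{2\beta}\|V\theta r_0\|_{L^2L^2}^{1-2\beta}
\lesssim L^2(1+\|V\|_{L^\infty})^{1-2\beta}\|\bfr(0)\|_{\mcH^{1/2}}.
$$
Set $H={\bf1}_{t>0}e^{-Lt}(F+V\theta r_0)$. We apply Lemma \ref{lem:emb}-(iii)
with $\chi$ equal to $e^{-Lt}$ times a fixed cutoff, which is supported in
$[-1,T+2]$ and equals $1$ on $[0,T+1]$. This gives
$$
\|H\|_{\mcX_L^{-1/2}}\le\|H\|_{\mcX^{-\beta}}
\lesssim Le^L\|F+V\theta r_0\|_{\mcX^{-\beta}}.
$$

Let $J_L$ be the convolution in time with
${\bf1}_{t>0}e^{-Lt}\sin(t|\nabla|)/|\nabla|$. Its symbol is the inverse of
$(L+i\omega)^2+|k|^2$, and
$$
\big|(L+i\omega)^2+|k|^2\big|
=\big|L+i(\omega+|k|)\big|\,\big|L+i(\omega-|k|)\big|\ge\tfrac12m_L.
$$
Hence $J_L$ maps $\mcX_L^{-1/2}$ to $\mcX_L^{1/2}$ with norm at most $2$. With
$c_0=1/4$, the Neumann series gives a solution of $y=J_L(Vy+H)$ such that
$$
\|y\|_{L^2L^2}\lesssim\|y\|_{\mcX_L^{1/2}}\lesssim\|H\|_{\mcX_L^{-1/2}}.
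$$
Every term of the series vanishes for $t<0$. Therefore $e^{Lt}y$ and $r-r_0$
satisfy the same Duhamel equation on $[0,T]$. Since $V$ is bounded, they coincide
there by Gronwall's inequality in $L^2$. The claim follows from
$L^3e^{(T+1)L}\lesssim e^{(T+2)L}$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Hyperbolic Anderson model}\label{sec:app}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $\xi=(\xi_1,\dots,\xi_n)$ be independent white noises on $\bbT^2$. We denote
by $\bar\xi$ the spatial average of $\xi$, and set $X=(-\Delta)^{-1}(\xi-\bar\xi)$.
A \emph{mollifier} is a function $\rho\in C_c^\infty(\bbR^2)$ of integral one. We
write $\rho_\eps=\eps^{-2}\rho(\cdot/\eps)$ and $X_\eps^\rho=\rho_\eps*X$, so that
$\rho_\eps*\xi=\bar\xi-\Delta X_\eps^\rho$. For two mollifiers, we define
$$
C_{\eps,\eps'}^{\rho,\rho'}
=-\frac1{2\pi}\iint\log|x-y|\,\rho_\eps(x)\rho'_{\eps'}(y)\,dx\,dy.
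$$
The constant in \eqref{eq:ren} is $C_\eps=C_{\eps,\eps}^{\rho,\rho}$, that is,
$c_\rho=C_{1,1}^{\rho,\rho}$. Thus \eqref{eq:ren} is the equation \eqref{eq:E} for
the triple $(X_\eps^\rho,\bar\xi,C_\eps)$.

\subsection{Convergence of models}

The bounds in this subsection are standard; for \eqref{eq:noise} see also
\cite{Ve11}. They are the only probabilistic input.

\begin{prop}\label{prop:noise}
Fix a finite set of mollifiers. Almost surely, there exist $R<\infty$ and
$\bbX_{ij}\in H^{-1}$ such that the following hold for all $\rho,\rho'$ in this
set and all $\eps,\eps'\in(0,1/2]$.
\begin{enumerate}
\item If $\eps\in[1/K,2/K]$, then $(X_\eps^\rho,\bar\xi,C_\eps)$ is a model at
scale $K$. Moreover,
$$\|X_\eps^\rho-X\|_{L^\infty}\le R\eps|\log\eps|^{3/2}.$$
\item For all $i,j$, we have
$$
\big\|\nabla X_{i,\eps}^\rho\cdot\nabla X_{j,\eps'}^{\rho'}
-\delta_{ij}C_{\eps,\eps'}^{\rho,\rho'}-\bbX_{ij}\big\|_{H^{-1}}
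\le R(\eps\vee\eps')^{1/2}.
$$
\end{enumerate}
\end{prop}

\begin{proof}
(i) The Gaussian field $NP_NX$ has pointwise variance $O(1)$, so
$\bbE\|NP_NX\|_{L^p}\lesssim\sqrt p$ uniformly over $p\in[2,\infty)$. Bernstein's
inequality with $p=2+\log N$ gives
$\bbE\|NP_NX\|_{L^\infty}\lesssim(\log2N)^{1/2}$. It also shows that
$\|NP_NX\|_{L^p}$ is a Lipschitz function of the noise, in the Cameron--Martin
directions, with constant $O(N^{-2/p})$. By Gaussian concentration and the
Borel--Cantelli lemma, almost surely
\begin{equation}\label{eq:noise}
\sup_N\big\{N\|P_NX\|_{L^{16}}+N(\log2N)^{-1/2}\|P_NX\|_{L^\infty}\big\}<\infty.
\end{equation}
On the range of $P_N$ and in any $L^p$, the convolution with $\rho_\eps$ has norm
$O(1\wedge(\eps N)^{-3})$, and its difference from the identity has norm
$O(1\wedge\eps N)$. This gives (i).

(ii) The Green function of $-\Delta$ on $\bbT^2$ differs from
$-\frac1{2\pi}\log|x|$ by a function which is smooth near the origin. Hence there
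is a constant $c_\Lambda$ such that
$$
\bbE\big[\nabla X_{i,\eps}^\rho\cdot\nabla X_{j,\eps'}^{\rho'}\big]
=\delta_{ij}\big\{C_{\eps,\eps'}^{\rho,\rho'}+c_\Lambda+O(\eps\vee\eps')\big\}.
$$
For Fourier multipliers $\varphi,\varphi'$, let $B(\varphi,\varphi')$ be the Wick
product of $\nabla\varphi(D)X_i$ and $\nabla\varphi'(D)X_j$. By Wick's formula,
\begin{equation}\label{eq:wick}
\bbE\|B(\varphi,\varphi')\|_{H^{-1}}^2
\lesssim\sum_{k,k'\ne0}
\frac{|\varphi(k)\varphi'(k')|^2}{|k|^2|k'|^2\langle k+k'\rangle^2}
\lesssim\|\varphi'\|_\infty^2\sum_{k\ne0}\frac{|\varphi(k)|^2}{|k|^{7/2}},
\end{equation}
and the same holds with $\varphi$ and $\varphi'$ exchanged. In particular,
$B(1,1)$ is well defined, and it is the $L^2$ limit of
$B(\widehat\rho(\eps\cdot),\widehat{\rho'}(\eps'\cdot))$ for any pair of
mollifiers. We set $\bbX_{ij}=B(1,1)+\delta_{ij}c_\Lambda$.

For $k\neq0$, write
$\widehat\rho(\eps k)=\int_\eps^\infty\varphi_\nu(k)\frac{d\nu}\nu$ with
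$\varphi_\nu(k)=-\nu k\cdot(\nabla\widehat\rho)(\nu k)$, and similarly for
$\rho'$. Since $|\varphi_\nu(k)|\lesssim\nu|k|\wedge(\nu|k|)^{-1}$,
\eqref{eq:wick} gives
$$
\bbE\|B(\varphi_\nu,\varphi'_{\nu'})\|_{H^{-1}}
\lesssim\min\{\nu^{3/4},\nu^{-1},\nu'^{3/4},\nu'^{-1}\}.
$$
Consequently, the random variable
$$
\int_0^\infty\!\!\int_0^\infty(1\wedge\nu\wedge\nu')^{-1/2}
\|B(\varphi_\nu,\varphi'_{\nu'})\|_{H^{-1}}\frac{d\nu}\nu\frac{d\nu'}{\nu'}
$$
has a finite expectation. The difference
$B(1,1)-B(\widehat\rho(\eps\cdot),\widehat{\rho'}(\eps'\cdot))$ is the integral of
$B(\varphi_\nu,\varphi'_{\nu'})$ over the region $\{\nu<\eps\}\cup\{\nu'<\eps'\}$,
on which $\nu\wedge\nu'\le\eps\vee\eps'$. This proves (ii).
\end{proof}

From now on we fix a realization for which Proposition \ref{prop:noise} holds,
and enlarge $R$ whenever necessary.

\subsection{Cauchy estimate between neighbouring scales}

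\begin{prop}\label{prop:cauchy}
Let $\kappa\in(0,1/3]$ and $\sigma<1$. For $a\in\{0,1\}$, let $u^a$ solve
\eqref{eq:ren} with a mollifier $\rho^a$, a parameter $\eps_a\in[1/K,2/K]$, and an
initial value $\bfv^a$. Suppose that
$$
\|\bfv^a\|_{\mcH^1}\le R\ell^{1/2},\qquad
\|\bfv^1-\bfv^0\|_{\mcH^{1/2}}\le RK^{-\kappa},
$$
and that one of the following conditions holds.
\begin{itemize}
\item[(a)] $(\rho^0,\eps_0)=(\rho^1,\eps_1)$.
\item[(b)] $\|\bfv^a\|_{\mcH^2}\le RK^2$ for $a\in\{0,1\}$.
\end{itemize}
Then there is $\delta>0$, depending only on $\kappa$ and $\sigma$, such that
$$
\sup_{|t|\le T}\|\bfu^1(t)-\bfu^0(t)\|_{\mcH^\sigma}\lesssim K^{-\delta}.
$$
\end{prop}

\begin{proof}
By time reversal it is enough to consider $t\in[0,T]$. By Lemma
\ref{lem:energy}-(i), we may assume that $K$ is large.

\medskip\noindent{\bf(1) Linearization.}
Set $Y^a=X_{\eps_a}^{\rho^a}$, $Z=Y^1-Y^0$, and
$C^{aa'}=C_{\eps_a,\eps_{a'}}^{\rho^a,\rho^{a'}}$. For $\lambda\in[0,1]$, the
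triple $(Y,\bar\xi,C)$ defined by
$$
Y=Y^0+\lambda Z,\qquad
C=(1-\lambda)^2C^{00}+2\lambda(1-\lambda)C^{01}+\lambda^2C^{11}
$$
is a model at scale $K$. A dot denotes the derivative in $\lambda$, and all the
estimates below are uniform in $\lambda$. We have $|\dot C|\lesssim\ell$. By
Proposition \ref{prop:noise} and \eqref{eq:Y},
\begin{equation}\label{eq:Z}
\|Z\|_{L^\infty}\lesssim K^{-1}\ell^{3/2},\qquad
\|\nabla Z\|_{L^{16}}\lesssim\ell^{1/2},\qquad
\|\Omega_{ij}\|_{H^{-1}}\lesssim K^{-1/2},
\end{equation}
where $\Omega_{ij}=\nabla Y_i\cdot\nabla Z_j-\frac12\delta_{ij}\dot C$. Indeed,
$\bbX_{ij}$ cancels when $\Omega_{ij}$ is expanded in terms of $Y^0$ and $Y^1$.

Let $u$ solve \eqref{eq:E} for this model with the initial value
$(1-\lambda)\bfv^0+\lambda\bfv^1$. On $[0,T]$, we have
$$
(\Box-V)\dot u=-g_j(u)\Delta Z_j-\dot C\,(g_jg_j')(u),
$$
where
$$
V=\theta\big\{g_i'(u)(\zeta_i+\bar\xi_i)-C\,(g_ig_i')'(u)\big\}.
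$$
By Lemma \ref{lem:energy}-(iii), the functions $\theta g_i'(u)$ and
$b_j=\theta g_j(u)$ are modelled waves. Theorem \ref{thm:mult} therefore gives
$|V|_L\le c_0$ for $L=\ell^{9/10}$ and large $K$. Also
$\|V\|_{L^\infty}\lesssim K\ell^{1/2}$.

We remove the leading part of the response by setting $r=\dot u-b_jZ_j$. Then
$(\Box-V)r=F$ on $[0,T]$, where
\begin{equation}\label{eq:F}
F=2\nabla b_j\cdot\nabla Z_j-Z_j\Box b_j+Vg_j(u)Z_j-\dot C\,\theta\,(g_jg_j')(u).
\end{equation}
At $t=0$, the function $b_jZ_j$ is $O(K^{-1}\ell^{3/2})$ in $L^2$ and
$O(\ell^{1/2})$ in $H^1$, and its time derivative is $O(K^{-1}\ell^2)$ in $L^2$.
Hence
\begin{equation}\label{eq:r0}
\|\bfr(0)\|_{\mcH^{1/2}}\lesssim K^{-\kappa}+K^{-1/2}\ell\lesssim K^{-\kappa}.
\end{equation}

\medskip\noindent{\bf(2) Estimate of the forcing.}
In case (a) we have $F=0$, so assume (b). By Lemma \ref{lem:energy} and the
Gagliardo--Nirenberg inequality, for $t\in I$,
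$$
\big\||\partial u|^2\big\|_{L^{4/3}}
\lesssim\|\partial u\|_{L^2}^{3/2}\|\partial u\|_{H^1}^{1/2}\lesssim K\ell^{3/4}.
$$
Together with \eqref{eq:chain}, \eqref{eq:E}, and \eqref{eq:Y}, this gives
$\|\Box b_j\|_{L^\infty L^{4/3}}\lesssim K\ell$. Then \eqref{eq:Z} yields
$$
\|F\|_{L^2L^{4/3}}\lesssim\ell^3.
$$
Moreover, $F\in L^2L^2$ because $\partial u\in H^1\subset L^4$.

Next we compute $Q_sF$. By \eqref{eq:R2} and \eqref{eq:R1}, respectively,
\begin{align*}
2\nabla b_j\cdot\nabla Z_j-Z_j\Box b_j
&\simeq\theta\,(g_ig_j')(u)\,\nabla Y_i\cdot\nabla Z_j,\\
Vg_j(u)Z_j&\simeq\theta\,(g_i'g_j)(u)\,\nabla Y_i\cdot\nabla Z_j.
\end{align*}
In the second line we used that the part of $V$ not containing $\zeta$ is
$O(\ell)$ in $L^\infty$. The last term of \eqref{eq:F} now combines with these two:
$$
F\simeq\theta\,(g_ig_j)'(u)\,\Omega_{ij}.
$$
This is the only step of the proof where the value of the renormalization
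constant matters. By \eqref{eq:R3} and \eqref{eq:Z},
$$
\|Q_sF\|_{L^2L^2}\lesssim s^{-1}K^{-1}\ell^{5/2}+s^{-1/2}K^{-1/2}\ell^{1/2}.
$$
Lemma \ref{lem:split}-(iii) with $s=K^{-1/2}$ gives
\begin{equation}\label{eq:Fsmall}
\|F\|_{\mcX^{-17/36}}\lesssim K^{-1/150}.
\end{equation}

\medskip\noindent{\bf(3) Conclusion.}
Choose $\beta\in[17/36,1/2)$ such that $1-2\beta\le\kappa/8$. By Proposition
\ref{prop:resolvent}, \eqref{eq:r0}, and \eqref{eq:Fsmall},
$$
\|r\|_{L^2([0,T]\times\bbT^2)}
\lesssim e^{(T+2)\ell^{9/10}}\big(K^{-1/150}+K^{-3\kappa/4}\big)
\lesssim K^{-\delta_0},\qquad\delta_0=\frac1{200}\wedge\frac\kappa2.
$$
The same bound holds for $\dot u=r+b_jZ_j$. Integrating over $\lambda$, we obtain
it for $w=u^1-u^0$.

It remains to improve the topology. By Lemma \ref{lem:energy}-(i), the norms
$\|w\|_{H^1}$, $\|\partial_tw\|_{L^2}$, and $\|\partial_t^2w\|_{H^{-2}}$ are
$O(\ell)$ on $[0,T]$. Averages and difference quotients over time intervals of
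length $h\in(0,1/2]$ give
$$
\sup_t\|w\|_{L^2}\lesssim h^{-1/2}K^{-\delta_0}+h\ell,\qquad
\sup_t\|\partial_tw\|_{H^{-2}}\lesssim h^{-1}\sup_t\|w\|_{L^2}+h\ell.
$$
Taking $h=K^{-\delta_0/2}$ in the first inequality and $h=K^{-\delta_0/4}$ in the
second, we find that $(w,\partial_tw)$ is $O(K^{-\delta_0/5})$ in
$L^2\times H^{-2}$. Interpolation with the $\mcH^1$ bound completes the proof.
\end{proof}

\subsection{Renormalization of the hyperbolic Anderson model}

We construct the flow on a space that allows a logarithmic divergence of the
energy. Let $\Pi_K$ be the Fourier projection onto $\{|k|\le K\}$. We define
$\mcH_{\log}$ by the norm
$$
\|\bfu\|_{\log}=\sup_{K\ge4}\,(\log K)^{-1/2}\|\Pi_K\bfu\|_{\mcH^1}.
$$
Then $\mcH^1\subset\mcH_{\log}\subset\mcH^\sigma$ for every $\sigma<1$. A dyadic
decomposition shows that, for $\|\bfu\|_{\log}\le R$ and $\eps\le1/4$,
\begin{equation}\label{eq:data}
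\|\rho_\eps*\bfu\|_{\mcH^1}\lesssim|\log\eps|^{1/2},\qquad
\|\rho_\eps*\bfu\|_{\mcH^2}\lesssim\eps^{-2},\qquad
\|\rho_\eps*\bfu-\bfu\|_{\mcH^{1/2}}\lesssim\eps^{1/3}.
\end{equation}
We denote by $\{\Psi_t^\eps\}_{t\in\bbR}$ the flow of \eqref{eq:ren} on $\mcH^1$.

\begin{thm}\label{thm:main}
Let $g\in C_b^3(\bbR;\bbR^n)$ and let $\rho$ be a mollifier. Almost surely, there
is a one-parameter group $\{\Psi_t\}_{t\in\bbR}$ of maps
$\mcH_{\log}\to\mcH_{\log}$ with the following properties. Below, $T$ and $R$ are
arbitrary, and the implicit constants depend on the realization of the noise.
\begin{enumerate}
\item (Convergence) For any $\kappa>0$ and $\sigma<1$, there is a deterministic
$\delta=\delta(\kappa,\sigma)>0$ such that
$$
\sup_{|t|\le T}\|\Psi_t^\eps\bfv-\Psi_t\bfu\|_{\mcH^\sigma}\lesssim\eps^\delta
$$
whenever $\eps\le1/4$ and
$$
\|\bfu\|_{\log}\le R,\qquad\|\bfv\|_{\mcH^1}\le R|\log\eps|^{1/2},\qquad
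\|\bfv-\bfu\|_{\mcH^{1/2}}\le R\eps^\kappa.
$$
In particular, $\Psi_\cdot^\eps\bfu\to\Psi_\cdot\bfu$ in $C([-T,T];\mcH^\sigma)$
for every $\bfu\in H^1\times L^2$.
\item (Stability) For any $\sigma<1$, there is a deterministic $\delta>0$ such
that, if $\|\bfu\|_{\log}\le R$ and $\|\bfu'\|_{\log}\le R$, then
$$
\sup_{|t|\le T}\|\Psi_t\bfu\|_{\log}\lesssim1,\qquad
\sup_{|t|\le T}\|\Psi_t\bfu-\Psi_t\bfu'\|_{\mcH^\sigma}
\lesssim\|\bfu-\bfu'\|_{\mcH^{1/2}}^\delta.
$$
\item (Independence of the mollifier) The flows obtained from two mollifiers
coincide almost surely.
\item (Equation) For any $\bfu\in\mcH_{\log}$, the first component $u(t)$ of
$\Psi_t\bfu$ satisfies
$$
\Box u=\lim_{\eps\downarrow0}
\big\{g_i(u)\xi_{i,\eps}-\widetilde C_\eps\,(g_ig_i')(u)\big\},\qquad
\widetilde C_\eps=-\frac1{2\pi}\int\log|x|\,\rho_\eps(x)\,dx,
$$
in the sense of distributions on $\bbR\times\bbT^2$.
\end{enumerate}
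\end{thm}

\begin{proof}
{\bf(1) Convergence.} Let $\bfu\in\mcH_{\log}$. By \eqref{eq:data} and case (b) of
Proposition \ref{prop:cauchy}, the functions
$t\mapsto\Psi_t^{1/K}(\rho_{1/K}*\bfu)$ at two consecutive dyadic values of $K$
differ by $O(K^{-\delta})$ in $C([-T,T];\mcH^\sigma)$. Hence they converge at this
rate, and we define $\Psi_t\bfu$ as the limit.

Let $\eps$ and $\bfv$ be as in (i). We may assume $\kappa\le1/3$. Choose a dyadic
$K$ with $\eps\in[1/K,2/K]$. Case (a) compares $\Psi_t^\eps\bfv$ with
$\Psi_t^\eps(\rho_{1/K}*\bfu)$, and case (b) compares the latter with
$\Psi_t^{1/K}(\rho_{1/K}*\bfu)$. This proves (i). The same argument applies when
$\Psi^\eps$ is defined by another mollifier, which proves (iii).

\medskip\noindent{\bf(2) Stability and the group property.}
Take $\delta\in(0,1)$ from (i) with $\kappa=1/3$ and $\sigma=1/2$, and set
$\eps=K^{-1/\delta}$. By (i) and Lemma \ref{lem:energy}-(i),
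$$
\|\Pi_K\Psi_t\bfu\|_{\mcH^1}
\lesssim\|\Psi_t^\eps(\rho_\eps*\bfu)\|_{\mcH^1}+K^{1/2}\eps^\delta
\lesssim(\log K)^{1/2}.
$$
This is the first bound in (ii). For the second, we may assume that
$\eps:=\|\bfu-\bfu'\|_{\mcH^{1/2}}$ lies in $(0,1/4]$. Then $\bfv=\rho_\eps*\bfu$
satisfies the assumption of (i) for both $\bfu$ and $\bfu'$, and the triangle
inequality gives the claim.

For fixed $t'$, the element $\bfv=\Psi_{t'}^\eps(\rho_\eps*\bfu)$ satisfies the
assumption of (i) for $\Psi_{t'}\bfu$, with $\kappa=\delta$. Letting
$\eps\downarrow0$ in $\Psi_t^\eps\bfv=\Psi_{t+t'}^\eps(\rho_\eps*\bfu)$, we obtain
$\Psi_t\Psi_{t'}=\Psi_{t+t'}$.

\medskip\noindent{\bf(3) Equation.}
With the same $\delta$, set $\eps'=\eps^{3/\delta}$. Let $v$ solve \eqref{eq:ren}
with the parameter $\eps'$ and the initial value $\rho_{\eps'}*\bfu$. Then
$\sup_{|t|\le T}\|v-u\|_{L^2}\lesssim\eps^3$. Let $\psi$ be a test function
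supported in $(-T,T)\times\bbT^2$.

We apply Theorem \ref{thm:reconst} with $K=1/\eps'$, $Y=X_{\eps'}^\rho$,
$Z=X_{\eps'}^\rho-X_\eps^\rho$, and the modelled waves $\psi g_j(v)$. Here
$\ell\lesssim|\log\eps|$ and $\|Z\|_{L^\infty}\lesssim\eps|\log\eps|^{3/2}$. Since
$|\int F|=|\int Q_1F|\lesssim\|Q_1F\|_{L^1L^2}$, the estimates \eqref{eq:R2} and
\eqref{eq:R3} and Proposition \ref{prop:noise}-(ii) give
\begin{align*}
\int\psi\,g_j(v)(\xi_{j,\eps'}-\xi_{j,\eps})
&=\int\psi\,(g_ig_j')(v)\,\nabla Y_i\cdot\nabla Z_j+o(1)\\
&=\big(C_{\eps'}-C_{\eps',\eps}^{\rho,\rho}\big)\int\psi\,(g_ig_i')(v)+o(1).
\end{align*}
By the equation for $v$, this means that
$$
\int v\,\Box\psi
=\int\psi\big\{g_i(v)\xi_{i,\eps}-C_{\eps',\eps}^{\rho,\rho}\,(g_ig_i')(v)\big\}+o(1).
$$
We have $|C_{\eps',\eps}^{\rho,\rho}-\widetilde C_\eps|\lesssim\eps'/\eps$ and
$\|\xi_\eps\|_{L^\infty}+|\widetilde C_\eps|\lesssim\eps^{-2}$. So we can replace
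$C_{\eps',\eps}^{\rho,\rho}$ by $\widetilde C_\eps$ and $v$ by $u$ at the cost of
another $o(1)$. This proves (iv).
\end{proof}

Since $C_\eps$ does not depend on the size of the torus, the convergence extends
to the plane.

\begin{cor}\label{cor:plane}
Let $\xi_1,\dots,\xi_n$ be independent white noises on $\bbR^2$. Almost surely,
for every initial value in $H^1_{\rm loc}(\bbR^2)\times L^2_{\rm loc}(\bbR^2)$, the
solutions $(u_\eps,\partial_tu_\eps)$ of \eqref{eq:ren} on $\bbR\times\bbR^2$
converge in $C([-T,T];H^\sigma_{\rm loc}\times H^{\sigma-1}_{\rm loc})$ for all
$T>0$ and $\sigma<1$. The limit does not depend on the mollifier.
\end{cor}

\begin{proof}
Fix an integer $T$. By the finite speed of propagation, the restriction of
$u_\eps$ to $[-T,T]\times\{|x|\le T\}$ depends, for small $\eps$, only on the
initial value and the noise in $\{|x|\le2T+1\}$. Let $\Lambda=4T+6$. We cut off
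the initial value outside $\{|x|\le2T+1\}$ so that it is supported in the centered
square of side $\Lambda$, and restrict the noise to this square. Extending both
periodically, we apply Theorem \ref{thm:main}. It remains to intersect the
resulting events over $T$.
\end{proof}

\begin{rem}
For $n=2$ and $g=(\cos,\sin)$, we have $g_ig_i'=0$. Thus the wave equation
$\Box u=\xi_1\cos u+\xi_2\sin u$, whose potential is that of the random field
$XY$ model \cite{CO82}, has global solutions without any counterterm.
\end{rem}

\end{document}
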